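\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rm}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Failure of Asymptotic Compactness for an Intercritical NLS in Dimension Three\footnote{MSC classes: 35Q55, 35B40}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the translation-invariant Schr\"odinger equation $iu_t+\Delta u+g(|u|^2)u=0$ with a mass-supercritical, energy-subcritical nonlinearity. Tao proved that in dimensions $d\geq 5$ every radial solution bounded in $H^1$ approaches a compact set once a free wave is subtracted. We show that this is false for $d=3$. We construct $g\in C_c^\infty((0,\infty))$, a soliton $e^{it}Q$ and a global radial solution such that, for some $a_1>0$,
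\[
 u(x,t)=e^{it}Q(x)+e^{it\Delta}u_+ + a_1\,t^{-1/5}e^{5it^{1/5}}\,\frac{e^{-|x|/t^{2/5}}}{\langle x\rangle}+o_{H^1}(1),\qquad t\to+\infty .
\]
The third term has positive limiting mass, which is neither radiated nor localized. Thus spreading weakly localized states, in the sense of Liu and Soffer, occur for a purely nonlinear intercritical equation.
\end{abstract}

\section{Introduction}

\subsection{Background}

Consider the nonlinear Schr\"odinger equation
\[
 \left\{\begin{array}{ll} i\partial_t u+\Delta u+F(u)=0, & (x,t)\in\Rm^d\times\Rm;\\ u(\cdot,0)=u_0\in H^1(\Rm^d), & \end{array}\right.\qquad (NLS)
\]
where $F(u)=g(|u|^2)u$ and $g$ is real. We call $F$ \emph{intercritical} if $|F(u)|\lesssim|u|^p$, $|F'(u)|\lesssim |u|^{p-1}$ and $F'$ obeys the corresponding H\"older bound, for some $1+\frac4d<p<1+\frac4{d-2}$. The soliton resolution conjecture for bounded solutions of such equations has two halves.
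\begin{itemize}
 \item Compactness: after a free wave is removed, what is left stays localized, near the origin in the radial case and near finitely many points in general. This is a form of the ``petite conjecture'' of Soffer \cite{sofferICM}; see \cite{tao07}.
 \item Rigidity: the localized pieces are solitons, at least generically.
\end{itemize}
This paper is about the first half. We recall what is known about it.

\paragraph{High dimensions} In five or more dimensions, compactness holds for every intercritical nonlinearity and every bounded solution.

\begin{theorem}[Tao \cite{tao07}]\label{tao}
Let $d\geq5$, let $F$ be intercritical and let $E>0$. There is a compact set $K\subset H^1$ with the following property. For every radial solution with $\sup_{t\geq0}\|u(t)\|_{H^1}\leq E$ there is $u_+\in H^1$ such that
\[
 \lim_{t\to+\infty}{\rm dist}_{H^1}\left(u(t)-e^{it\Delta}u_+,K\right)=0 .
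\]
\end{theorem}

The same paper contains a non-radial version modulo translations, and \cite{tao08} treats defocusing equations with a potential. The proof integrates the dispersive decay $t^{-d/2}$ twice, and it leaves open whether the restriction on the dimension is necessary.

\paragraph{Dimension three} For $d=3$, Tao \cite{tao04} (for the cubic equation) and Liu and Soffer \cite{ls} (for general interactions) decompose a bounded radial solution into a free wave and a \emph{weakly localized} part. Their estimates allow some of the mass of this part to sit at $|x|\sim t^\alpha$ with frequency $|\xi|\sim t^{-\alpha}$, where $0<\alpha\leq1/2$. The question is whether this ever happens; see also the survey \cite{sofferrev}.

\paragraph{Known examples of slow spreading} Soffer and Wu \cite{sw} constructed spreading states with the help of time-dependent self-similar potentials, and asked whether a purely nonlinear equation can have them. A related linear effect for time-dependent point interactions goes back to Yafaev \cite{yafaev}. In mass-critical problems a soliton can flatten without losing mass. Examples are the solutions of Martel and Pilod \cite{mp} for the critical KdV equation and the pseudo-conformal images of the log-log solutions of \cite{mr}. This mechanism is not available for intercritical $F$. The recent preprint \cite{wl} also concerns the existence of weakly localized states for focusing NLS. We have not been able to compare its results with ours in detail, and we use nothing from it.

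\subsection{Main Results}

We show that Theorem \ref{tao} is false in dimension three. The example has the following features.
\begin{itemize}
 \item The equation is scalar, autonomous and translation-invariant. There is no potential.
 \item The nonlinearity is smooth and vanishes for small and for large $|u|$. Hence it is intercritical with any $p\in(7/3,5)$. By conservation of mass and energy, all $H^1$ solutions are global and bounded in $H^1$ (see \cite{caz}).
 \item The spreading part is explicit, and it is described for all large times.
\end{itemize}

\begin{theorem}\label{main}
Let $d=3$. There exist a real function $g\in C_c^\infty((0,\infty))$, a positive radial solution $Q\in H^1$ of $\Delta Q-Q+F(Q)=0$, a number $a_1>0$, a function $u_+\in H^1$ and a radial solution $u\in C(\Rm;H^1)\cap L^\infty(\Rm;H^1)$ of (NLS) such that
\[
 \lim_{t\to+\infty}\left\|u(t)-e^{it}Q-e^{it\Delta}u_+-u_{\rm halo}(t)\right\|_{H^1(\Rm^3)}=0,
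\]
where
\[
 u_{\rm halo}(x,t)=a_1\,t^{-1/5}e^{5it^{1/5}}\langle x\rangle^{-1}e^{-|x|/t^{2/5}} .
\]
\end{theorem}

Note that $\|u_{\rm halo}(t)\|_{L^2}^2\to2\pi a_1^2$, while $\|\nabla u_{\rm halo}(t)\|_{L^2}\to0$.

\begin{corollary}\label{cor}
This solution has no decomposition
\[
 u(t)=e^{it\Delta}\tilde u_++\sum_{n=1}^{n_0} v_n(\cdot-x_n(t),t)+o_{L^2}(1),\qquad t\to+\infty,
\]
with $\tilde u_+\in L^2$ and all $v_n(t)$ in a fixed compact subset of $L^2$. In particular, Theorem \ref{tao} and its non-radial version both fail for $d=3$.
\end{corollary}

\begin{remark}
Both $g$ and the initial data are specially chosen, and we claim no spatial decay of the data beyond $H^1$. The theorem says nothing about pure powers, about generic solutions, or about $d=4$.
\end{remark}

\subsection{The idea}

\paragraph{A halo bound by a resonance} We choose $g$ so that the linearization at $Q$ has a resonance at the edge of its continuous spectrum. For the outer field $w=|x|u$, the soliton then acts to leading order as the boundary condition $w_r=-A|w|^2w$. If $A>0$, this condition binds a state $w=ae^{-Aa^2r}$ whose mass does not depend on $a$. We let $a$ tend to zero like $t^{-1/5}$. Nonlinear bound states that bifurcate from resonances of an external potential are studied in \cite{tw}.

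\paragraph{Radiation from the harmonics} Unlike an external potential, a soliton oscillates, so the halo generates harmonics in the continuous spectrum. This is the Fermi golden rule of \cite{sigal,sowe}. The second harmonic has size $t^{-2/5}$, which is not square integrable in time, so we tune $g$ to make it vanish outside the soliton. The higher harmonics are $O(t^{-3/5})$ and carry finite mass. As in \cite{tao16}, we first choose the profile and then read off the nonlinearity.

\paragraph{A formal solution} We expand in $\e=t^{-1/5}$. There are three real solvability conditions at each order. We meet them with the amplitude of the halo and the complex amplitude of the third harmonic, which is at our disposal because incoming waves are allowed. A flux formula shows that this system is nondegenerate.

\paragraph{An exact solution} We prove no stability estimate. Instead we solve for the correction inwards in $r$, which is easy for bounded time frequencies but leaves a singularity $b(t)/r$ at the origin. We cancel the singularity with two weak high-frequency waves that come in from infinity. They focus at the origin, where their cubic interaction acts as a point source. This is in the spirit of Coron's return method \cite{coron} and of the control by mode interaction of Agrachev and Sarychev \cite{as}.

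\subsection{The Structure of This Paper}

Section 2 lists the properties of $g$ that we need, together with some linear lemmas. Section 3 constructs an approximate solution, and Section 4 corrects it to an exact one. The nonlinearity is built in the Appendix.

\section{Preliminary Results}

\subsection{Notations}

\paragraph{Radial functions} From now on $d=3$, all functions are radial and $r=|x|$. A function is \emph{decaying} if it decays exponentially as $r\to\infty$ together with its derivatives. Solutions of radial ODEs are regular at the origin, so that $\Delta f=S$ means
\begin{equation}\label{volterra}
 f(r)=f(0)+\int_0^r r'(1-r'/r)S(r')\,dr' .
\end{equation}

\paragraph{Time frequencies} We write $b(t)=\int e^{-i\sigma t}\hat b(\sigma)\,d\sigma$ and call the support of $\hat b$ the \emph{spectrum} of $b$.

\paragraph{The rotating frame} We work with $v=e^{-it}u$, which solves
\begin{equation}\label{veq}
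 iv_t+\Delta v-v+F(v)=0 .
\end{equation}
We write $F'(v)z=F_u(v)z+F_{\bar u}(v)\bar z$.

\subsection{The Linearized Equation}

Let $Q>0$ be a stationary solution of \eqref{veq}, and put $W=g(Q^2)$ and $V=Q^2g'(Q^2)$. For $v=Q+y$ the equation reads
\begin{equation}\label{yeq}
 iy_t+\Delta y-y+Wy+V(y+\bar y)+N(y)=0,\qquad N(y)=F(Q+y)-F(Q)-F'(Q)y .
\end{equation}
On $y=fe^{-i\sigma t}+\bar he^{i\sigma t}$ the linear part acts as
\[
 \cL_\sigma\begin{pmatrix}f\\h\end{pmatrix}=\begin{pmatrix}\Delta f+(\sigma-1+W)f+V(f+h)\\ \Delta h+(-\sigma-1+W)h+V(f+h)\end{pmatrix}.
\]
On time-independent $y$ it acts as $L_+=\Delta-1+W+2V$ on $\re y$ and as $L_-=\Delta-1+W$ on $\im y$.

\begin{lemma}\label{high}
Suppose that $W,V$ are supported in $[0,\rho]$ and $\int(|W|+|V|)\,dr\leq M$. If $\sigma\geq\sigma_0(M)$ and $S$ is supported in $[0,\rho]$, then $\cL_\sigma(f,h)=S$ has exactly one solution $\cR_\sigma S$ with $f(0)=0$ and $h$ decaying. It depends smoothly on $\sigma$, and
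\[
 |\cR_\sigma S(r)|\lesssim\min\left\{1,\frac1{\sqrt\sigma\, r}\right\}\int_0^\rho|S(r')|\,r'dr' .
\]
\end{lemma}
\begin{proof}
Suppose first that $W=V=0$. Then $rf$ is obtained from $rS$ by the kernel $\mathbf 1_{r'<r}\sin(k(r-r'))/k$, where $k=\sqrt{\sigma-1}$. Likewise $rh$ is obtained by the Dirichlet Green function of $\partial_r^2-\sigma-1$. Both kernels are $O(\min\{r,\sigma^{-1/2}\})$. The terms with $W,V$ are a perturbation of size $O(M\sigma^{-1/2})$ in the norm $\sup r(|f|+|h|)$, and a Neumann series finishes the proof.
\end{proof}

The next proposition is proved in the Appendix.

\begin{proposition}[The nonlinearity]\label{design}
There is $\rho>1$ such that for each small $\delta>0$ there are a real $g\in C_c^\infty((0,\infty))$ and a smooth, positive, decreasing and decaying stationary solution $Q$ of \eqref{veq}, with $g=0$ on a neighbourhood of $[0,Q(\rho)^2]$, that have the following properties.
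\begin{itemize}
 \item[(a)] For every $\sigma\geq1$, the solution of $\cL_\sigma(f,h)=0$ with $(f,h)(0)=(0,1)$ has unbounded $h$. The solution of $L_+f=0$ with $f(0)=1$ is unbounded.
\end{itemize}
Hence for $\sigma\geq1$ there is a unique solution $e_\sigma=(f_\sigma,h_\sigma)$ of $\cL_\sigma e_\sigma=0$ with $f_\sigma(0)=1$ and $h_\sigma$ decaying. It is real.
\begin{itemize}
 \item[(b)] For $r\geq\rho$, the function $rf_1$ equals a constant $c_\infty\neq0$.
 \item[(c)] Let $S_\pm$ be the coefficients of $e^{\mp2it}$ in the quadratic part of $N(f_1e^{-it}+h_1e^{it})$. Then $\cL_2(f_*,h_*)=-(S_+,S_-)$ has a real solution with $h_*$ decaying and $f_*=0$ for $r\geq\rho$.
 \item[(d)] $|F_{uu\bar u}(Q(0))|\neq|F_{u\bar u\bar u}(Q(0))|$.
 \item[(e)] The following bounds hold uniformly in $\delta$. We have $|c_\infty|\simeq1$, and on $[0,\rho]$ we have $Q+|e_1|+|e_3|\lesssim1$ and $|f_*|+|h_*|\lesssim\delta^{-1}$. For $S$ supported in $[0,\rho]$, the decaying solution of $L_+f=S$, and the solution of $\cL_2(f,h)=S$ with $f(0)=0$ and $h$ decaying, are $O(\int|S|\,r\,dr)$ on $[0,\rho]$. Finally,
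 \begin{gather*}
  \int(|g'|+|g''|)(Q^2)\,r^2dr\lesssim1,\qquad \int(|g'|+|g''|)(Q^2)\,r\,dr\lesssim\delta^{-1},\\
  K_j:=\int g'''(Q^2)Q^4(f_1+h_1)^3(f_j+h_j)\,r^2dr\gtrsim\delta^{-2},\qquad j=1,3.
 \end{gather*}
\end{itemize}
\end{proposition}

We will use (a) in the following form. Let $\sigma\geq1$ and let $S$ be smooth with decaying second component. Then for each prescribed $f(0)$, the equation $\cL_\sigma(f,h)=S$ has exactly one solution with $h$ decaying. Indeed, the two equations decouple for $r\geq\rho$, and exactly one value of $h(0)$ removes the growing exponential from $h$. No condition is put on $f$ at infinity. Similarly, $L_+$ is invertible on decaying functions, and $L_-f=S$ has a decaying solution whenever $S$ is decaying and orthogonal to $Q$.

\subsection{Weighted Spaces in Time}

Fix a smooth positive function $\varpi$ with $\varpi(s)=|s|$ for $|s|\geq1$. For $T\geq1$ and $t\in\Rm$ put
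\[
 \e(t)=\big(T\varpi(t/T)\big)^{-1/5},\qquad \gamma(t)=5/\e(t),\qquad \vartheta(t)=t-\gamma(t).
\]
For $t\geq T$ we have $\e=t^{-1/5}$ and $\dot\gamma=\e^4$. Let $H_n$ be the space with norm $\|b\|_n=\|\e^{-n}b\|_{H^1(\Rm)}$.

\begin{lemma}\label{weights}
The following hold with constants independent of $T$.
\begin{itemize}
 \item[(a)] $\|b_1b_2\|_{n+n'}\lesssim\|b_1\|_n\|b_2\|_{n'}$ and $\|b\|_n\lesssim T^{-1/5}\|b\|_{n+1}$.
 \item[(b)] For $0\leq n\leq15$, a Fourier multiplier $M(\sigma)$ has norm $\lesssim\sup|M|+T^{-1}\|M\|_{C^3}$ on $H_n$.
 \item[(c)] For $c=\e^ne^{ij\gamma}$ with $n,j\in\mathbb Z$, there is a function $c^\flat$ with spectrum in $[-\frac12,\frac12]$ such that $c-c^\flat$ and all its derivatives are $O(\e^{n'})$ for every $n'$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) holds because $H^1(\Rm)$ is an algebra. For (b), note that $\|b\|_n\simeq\|\e^{-n}b\|_{L^2}+\|\e^{-n}\dot b\|_{L^2}$ and $\e^{-n}\simeq T^{n/5}\langle t/T\rangle^{n/5}$. The cases $n=0$ and $n=15$ follow from Plancherel's theorem and the Leibniz rule, and the others by interpolation.

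For (c), let $c^\flat$ be the convolution of $c$ with a Schwartz function that has spectrum in $[-\frac12,\frac12]$, integral one and vanishing higher moments. Each derivative of $c$ gains a factor $\e^4$, and $(\e(t-t')/\e(t))^{\pm1}\lesssim\langle t'\rangle$. The claim follows from Taylor's formula.
\end{proof}

\subsection{Radiative Functions}

\begin{definition}
A function $w(r,t)$ is \emph{radiative} if $w/r$ is continuous in $t$ with values in $H^1(\Rm^3)$, and there is $u_+\in H^1$ such that $e^{it}w/r-e^{it\Delta}u_+\to0$ in $H^1$ as $t\to+\infty$.
\end{definition}

\begin{lemma}\label{rad}
Let $w=\int e^{-i\sigma t}\hat w(r,\sigma)\,d\sigma$, where $\hat w$ is $C^1$ in $r$ and $\hat w(0,\sigma)=0$. Suppose that
\begin{itemize}
 \item for $r\leq\rho+1$ we have $\langle\sigma\rangle^{1/2}|\hat w|+|\hat w_r|\leq c(\sigma)$, where $\langle\sigma\rangle c\in L^2$;
 \item for $r\geq\rho+1$, $\hat w$ is a bounded solution of $\hat w_{rr}+(\sigma-1)\hat w=0$, and it vanishes if $|\sigma-1|<\frac12$.
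\end{itemize}
Then $w$ is radiative.
\end{lemma}
\begin{proof}
Since $c\in L^1$, the Riemann--Lebesgue lemma shows that $w(t)$ is continuous and tends to zero in $H^1(0,\rho+1)$. The same is true in $H^1(\rho+1,\infty)$ for the frequencies $\sigma\leq\frac12$.

For $\sigma=1+k^2\geq\frac32$ and $r\geq\rho+1$ we have $\hat w=c_+e^{ikr}+c_-e^{-ikr}$ with $|c_\pm|\lesssim c/k$. Changing variables from $\sigma$ to $k$ shows that this part of $e^{it}w$ is the restriction of $e^{it\partial_r^2}w_+$ for some $w_+\in H^1(\Rm)$. This free wave tends to zero locally in $H^1$, and its negative spatial frequencies tend to zero in $H^1(0,\infty)$. We may therefore replace $w_+$ by the odd function with the same positive frequencies, and take $u_+=w_+/r$.
\end{proof}

\section{An Approximate Solution}

In this section $\e=t^{-1/5}$. Let $\nu\geq100$ be a parameter, to be fixed in Section 4, and let $\kappa=\sqrt\nu$.

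\subsection{Formal Expansion near the Soliton}

We look for a solution of \eqref{yeq} of the form
\[
 y=\sum_{j,l}y_{j,l}(r,\e)\,e^{-i(j\vartheta+l\nu t)},\qquad \sigma_{j,l}=j+l\nu,
\]
where each $y_{j,l}$ is a formal power series in $\e$. On such series $\partial_t$ acts as $D=-\frac15\e^6\partial_\e$. We keep only the indices with $l=0$ or $|j|\leq\nu/2$, so that $|\sigma_{j,l}|\geq1$ unless $j=l=0$. Let $N_{j,l}$ be the Fourier coefficients, in the two angles $\vartheta$ and $\nu t$, of the Taylor series of $N(y)$. Fix a smooth real function $\chi_0$ supported in $r<\rho$ with $\int\chi_0Q\,r^2dr=1$.

For the retained indices we solve
\begin{equation}\label{hier}
 (\Delta+\sigma_{j,l}-1+W)y_{j,l}+V(y_{j,l}+\bar y_{-j,-l})=-N_{j,l}+(j\e^4-iD)y_{j,l}+\mathbf 1_{j=l=0}\,im\chi_0 .
\end{equation}
Here $m$ is an unknown real series, which we will make zero later. We require $y_{j,l}$ to be decaying when $\sigma_{j,l}\leq0$. We normalize by
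\[
 \rho\,y_{1,0}(\rho)=a,\qquad y_{2,0}(0)=c_\infty^{-2}f_*(0)a^2,\qquad y_{3,0}(0)=\zeta,\qquad y_{0,1}(0)=\kappa\eta,
\]
by $\im y_{0,0}(0)=0$, and by $y_{j,l}(0)=0$ for all other indices with $\sigma_{j,l}\geq1$. The parameters are series $a=O(\e)$ and $\zeta=O(\e^3)$, and $\eta=\e^3$. The wave with amplitude $\eta$ is needed only in Section 4.

To keep track of the terms, treat $a,\zeta,\eta$ as independent complex variables. Give $a,\zeta,\eta,\e^4$ the \emph{weights} $1,3,3,4$ and the \emph{charges} $(1,0)$, $(3,0)$, $(0,1)$, $(0,0)$. Conjugation keeps the weight and reverses the charge. Applying $iD$ keeps the charge and adds $5$ to the weight. A \emph{monomial} is a product of these variables, their conjugates and their images under powers of $iD$. We write $O_n$ for a sum of monomials of weight at least $n$.

\begin{lemma}\label{structure}
The system \eqref{hier} with these conditions has a unique formal solution with $y=O(\e)$. Each $y_{j,l}$ is a sum of monomials of charge $(j,l)$ whose coefficients are real smooth functions of $x$, and $im$ is a sum of monomials of charge $(0,0)$ with real coefficients. Moreover,
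\begin{equation}\label{orders}
 y_{j,l}=O_{|j|+3|l|},\qquad\hbox{and}\qquad y_{j,l}=O_3\ \hbox{ on }\{r\geq\rho\}\ \hbox{ if }\sigma_{j,l}>1 .
\end{equation}
\end{lemma}
\begin{proof}
We use induction on the weight. Apart from $m$, the terms of weight $n$ on the right side of \eqref{hier} involve only terms of $y$ of lower weight. They are decaying when $\sigma_{j,l}\leq0$, because $N_{j,l}=0$ for $r\geq\rho$.

For $\sigma_{j,l}\geq1$ we solve for $(y_{j,l},\bar y_{-j,-l})$ by Proposition \ref{design}(a). For $(j,l)=(1,0)$, part (b) allows us to prescribe the value at $\rho$ instead of the value at $0$. For $j=l=0$ we find $y_{0,0}\pm\bar y_{0,0}$ by inverting $L_\pm$, and the solvability condition for $L_-$ determines $m$. All these operations have real coefficients and respect the charge.

The first statement in \eqref{orders} follows from the charge. The second follows from the first, except for $y_{2,0}$. The term of weight two in $y_{2,0}$ is $c_\infty^{-2}a^2f_*$, which vanishes for $r\geq\rho$.
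\end{proof}

\subsection{A Flux Formula}

Put $J=\partial_r(ry_{1,0})(\rho)$. We now fix $\delta$ so small that the next lemma holds. This choice does not depend on $\nu$.

\begin{lemma}\label{flux}
If $\delta$ is small, there are real constants $A>0$, $B\neq0$ and $c_1,\dots,c_4$ such that, for real $a$,
\begin{align*}
 J&=-Aa^3+Ba^2\zeta+c_1a^5+c_2\e^4a+ic_3Da+O_7,\\
 m&=\tfrac23Ba^3\im\zeta+c_4\,aDa+O_8 .
\end{align*}
\end{lemma}
\begin{proof}
The monomials of charge $(1,0)$ and weight at most $6$ are $a$, $a^2\bar a$, $\bar a^2\zeta$, $a^3\bar a^2$, $\e^4a$ and $iDa$. The first does not appear in $J$, by Proposition \ref{design}(b). The non-real monomials of charge $(0,0)$ and weight at most $7$ are $\bar a^3\zeta$, $\bar a\,iDa$ and, up to sign, their conjugates. This gives the form of both expansions. It remains to study the coefficients of $a^2\bar a$, $\bar a^2\zeta$ and $\bar a^3\zeta$. For this we discard all monomials that contain $\eta$, $\bar\eta$, $\e^4$ or $D$, and we drop the index $l=0$.

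Let $v_j$ and $F_j$ be the Fourier coefficients of $v=Q+y$ and of $F(v)$. Then $\Delta v_j+(j-1)v_j+F_j=\mathbf 1_{j=0}\,im\chi_0$. Define the flux of the $j$-th harmonic by $\Phi_j=\rho^2\im(\bar v_j\partial_rv_j)(\rho)$. Multiplying by $\bar v_j$ and integrating gives
\[
 \Phi_j+\im\int_0^\rho\bar v_jF_j\,r^2dr=\mathbf 1_{j=0}\,m\,(1+O_2).
\]
Since $\bar vF(v)$ is real, $\sum_j\im(\bar v_jF_j)=0$. Since $\re(F(v)\partial_\vartheta\bar v)$ is a $\vartheta$-derivative, also $\sum_jj\im(\bar v_jF_j)=0$. Therefore
\[
 \sum_j(3-j)\Phi_j=3m\,(1+O_2).
\]
For $j\leq0$, the function $rv_j$ is a multiple of a real exponential on $r\geq\rho$, so $\Phi_j=0$. For $j=2$ and for $j\geq4$ we have $v_j=O_4$ on $r\geq\rho$, so $\Phi_j=O_8$. Finally $\Phi_1=a\im J$. This gives the coefficient $\frac23B$.

Next we pair the equation $\cL_1(y_1,\bar y_{-1})=-(N_1,\bar N_{-1})$ with $e_1/c_\infty$. Green's formula gives
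\[
 J=-c_\infty^{-1}\int(N_1f_1+\bar N_{-1}h_1)\,r^2dr .
\]
The cubic part of $N(y)$ is $\frac16g'''(Q^2)Q^4(y+\bar y)^3$ plus terms that contain only $g'$ and $g''$. The quadratic part contains only $g'$ and $g''$. By Proposition \ref{design}(e), the coefficients of $a^2$, $|a|^2$, $\bar a\zeta$ and their conjugates in $y$ are $O(\delta^{-1})$ on $[0,\rho]$. So all terms without $g'''$ contribute $O(\delta^{-1})$ to $A$ and $B$, and
\[
 A=\frac{K_1}{2c_\infty^4}+O(\delta^{-1}),\qquad B=-\frac{K_3}{2c_\infty^3}+O(\delta^{-1}).
\]
The lemma follows because $K_1,K_3\gtrsim\delta^{-2}$.
\end{proof}

\subsection{Matching with the Halo}

Let $a=\sum_{n\geq1}a_n\e^n$ be real. Outside the soliton we replace $ry_{1,0}$ by
\[
 \Psi=\sum_{n\geq1}\e^n\psi_n(\xi),\qquad \xi=\e^2(r-\rho).
\]
The function $e^{-i\vartheta}\Psi/r$ formally solves $iv_t+\Delta v-v=0$ if
\[
 \psi_n''-\psi_n=\tfrac i5\,(n-1+2\xi\partial_\xi)\psi_{n-1},\qquad\psi_0=0 .
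\]
We take the decaying solution with $\psi_n(0)=a_n$, which is a polynomial times $e^{-\xi}$. Multiplying by $e^{-\xi}$ and integrating gives
\[
 \psi_n'(0)=-a_n-\frac{i(n-2)}{10}\,a_{n-1}+\sum_{n'=2}^{n-1}i^{n'}c_{n,n'}\,a_{n-n'},\qquad c_{n,n'}\in\Rm .
\]

\begin{lemma}\label{match}
There are series $a$ and $\zeta$, with $a$ real and $a_1=A^{-1/2}$, such that $m=0$ and $J=\sum_n\e^{n+2}\psi_n'(0)$.
\end{lemma}
\begin{proof}
Write $a=\e(a_1+\e^2\alpha)$ and $\zeta=\e^3(\beta_1+i\e\beta_2)$ with real series $\alpha,\beta_1,\beta_2$. Note that $\e^2a-Aa^3=-2\e^5\alpha+O(\e^7)$. We divide the equation $m=0$ by $\e^7$, the imaginary part of the second equation by $\e^6$, and its real part by $\e^5$. By Lemma \ref{flux} the result is
\begin{align*}
 \tfrac23Ba_1^3\,\beta_2&=C_1+\e(\cdots),\\
 \tfrac1{10}(2+\e\partial_\e)\alpha+Ba_1^2\beta_2&=C_2+\e(\cdots),\\
 Ba_1^2\beta_1-2\alpha&=C_3+\e(\cdots).
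\end{align*}
Here $C_1,C_2,C_3$ are real constants. Each $(\cdots)$ is a real series whose $n$-th coefficient depends only on the coefficients of $\alpha,\beta_1,\beta_2$ of order at most $n$. Since $B\neq0$, these equations determine $\beta_2,\alpha,\beta_1$ order by order.
\end{proof}

With this choice, $ry_{1,0}$ and the expansion of $\Psi$ in $\e$ at fixed $r\geq\rho$ both solve $(\partial_r^2-\e^4+iD)w=0$, with the same Cauchy data at $\rho$. Hence they agree to all orders.

\subsection{Truncation}

From now on $y$, $y_{j,l}$ and $\Psi$ denote the series truncated after the order $\e^{20}$. The equations with $l\neq0$ and $|j|>\nu/2$, which we did not impose, hold trivially to this order.

\begin{proposition}\label{approx}
For large $t$ there are functions $U,z_0,z_1$, continuous in $t$ with values in $H^1$, such that
\[
 (i\partial_t+\Delta-1)(U+z_0+z_1)+F(U)=0
\]
and
\begin{itemize}
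 \item[(a)] $U=Q+y$ and $z_1=0$ for $r\leq\rho$;
 \item[(b)] $\|z_0\|_{H^2}+\|\partial_tz_0\|_{H^2}\lesssim\e^{16}$, and $rz_1$ is radiative;
 \item[(c)] $\|U-Q-e^{-it}u_{\rm halo}\|_{H^1}\to0$ as $t\to+\infty$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\chi$ be a smooth cut-off with $\chi=1$ for $r\leq\rho$ and $\chi=0$ for $r\geq\rho+1$. Split $y=y^-+y^0+y^+$ according to whether $\sigma_{j,l}<1$, $\sigma_{j,l}=1$ or $\sigma_{j,l}>1$. Put
\[
 U=Q+y^-+\chi\,(y^0+y^+)+(1-\chi)e^{-i\vartheta}\Psi/r .
\]
Since $\|\e^n\psi_n\|_{L^2(dr)}=O(\e^{n-1})$, only $Q$ and the term with $\psi_1=a_1e^{-\xi}$ survive as $t\to\infty$. This gives (c). For large $t$ we have $F(U)=0$ on $r\geq\rho$, and by Lemma \ref{match}
\[
 (i\partial_t+\Delta-1)U+F(U)=[\Delta,\chi]y^++O(\e^{21})
\]
in every Sobolev space $H^s$.

By \eqref{orders}, the commutator is a finite sum of terms $c(t)e^{-i\sigma t}\phi(r)$. In each of them $c=\e^ne^{ij\gamma}$ with $n\geq3$, $\sigma\geq2$, and $\phi$ is smooth and supported in $[\rho,\rho+1]$. Replace each $c$ by the function $c^\flat$ of Lemma \ref{weights}(c), with $T=1$, and call the result $S$. Then $S$ has compact spectrum in $[\frac32,\infty)$, and it is square integrable in time because $\e^3\in L^2$. The right side above equals $S+E$, with $E=O(\e^{21})$ in every $H^s$. Define
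\[
 r\hat z_1(r,\sigma)=-\int_0^r\frac{\sin k(r-r')}{k}\,r'\hat S(r',\sigma)\,dr',\qquad z_0(t)=-i\int_t^\infty e^{i(t-t')(\Delta-1)}E(t')\,dt',
\]
where $k=\sqrt{\sigma-1}$. These two functions cancel $S$ and $E$. The bound on $z_0$ follows by integration in time, and $rz_1$ is radiative by Lemma \ref{rad}.
\end{proof}

\section{Proof of Main Theorem}

On $r\leq\rho$ we extend $U=Q+y$ from $t\geq T$ to all $t\in\Rm$, using the functions $\e,\gamma,\vartheta$ of Section 2.3. For functions $w(r,t)$ on $(0,\infty)\times\Rm$ define
\[
 \cP_0w=iw_t+w_{rr}-w,\qquad \cP w=\cP_0w+\mathbf 1_{r\leq\rho}F'(U)w .
\]
Let $Y$ be the space of functions supported in $r\leq\rho$, with norm
\[
 \|S\|_Y=\int_0^\rho e^{\lambda r}\|S(r,\cdot)\|_{13}\,dr .
\]
We choose the large parameters in the order $\lambda,\nu,T$. Since $T$ comes last, the term $T^{-1}\|M\|_{C^3}$ in Lemma \ref{weights}(b) is always negligible. Pointwise bounds on the kernels below therefore give the corresponding bounds in the spaces $H_n$.

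\subsection{Solving Inwards}

The exponential weight in $Y$ is used as in a Carleman estimate.

\begin{lemma}\label{inward}
There are $\lambda,\Sigma,C$ and a linear operator $\cG$, all independent of $\nu$, such that the following holds for large $T$. For $S\in Y$ we have $\cP_0\cG S=S$ on $r>0$, the boundary value $b=\cG S|_{r=0}$ has spectrum in $[-\Sigma,\Sigma]$, and
\[
 \|\cP\cG S-S\|_Y\leq\tfrac14\|S\|_Y,\qquad \|b\|_{13}+\sup_{r\leq\rho}\|(\cG S-b)/r\|_{13}\leq C\|S\|_Y .
\]
\end{lemma}
\begin{proof}
Let $k=\sqrt{\sigma-1}$, with $\im k\geq0$. At frequency $\sigma$ the operator $\cP_0$ is $\partial_r^2+k^2$. It has two right inverses, with kernels
\[
 G_1=\mathbf 1_{r<r'}\frac{\sin k(r'-r)}k,\qquad G_2=-\frac{\sin(k\min\{r,r'\})\,e^{ik\max\{r,r'\}}}{k}.
\]
Put $K=\lambda e^{\lambda\rho}$. Let $0\leq\phi(\sigma)\leq1$ be smooth, equal to $1$ for $-\lambda^2\leq k^2\leq K^2$ and supported in $-(\lambda+1)^2\leq k^2\leq2K^2$. Let $\cG$ have the kernel $G=\phi G_1+(1-\phi)G_2$. Since $G_2$ vanishes at $r=0$, the spectrum of $b$ lies in the support of $\phi$.

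On the support of $\phi$ we have $|G_1|\leq e^{(\lambda+1)(r'-r)}/\lambda$. For $k^2\leq-\lambda^2$ we have $|G_2|\leq e^{-\lambda|r-r'|}/\lambda$, and for $k^2\geq K^2$ we have $|G_2|\leq1/K$. Hence
\[
 e^{\lambda(r-r')}|G(r,r',\sigma)|\leq e^\rho/\lambda,\qquad 0\leq r,r'\leq\rho,
\]
and $\mathbf 1_{r\leq\rho}\cG$ has norm $O(1/\lambda)$ on $Y$. The difference $F'(U)-F'(Q)$ and its time derivative are $O(\e)$. So for large $T$, multiplication by $F'(U)$ is bounded on $Y$ independently of $\lambda$ and $\nu$. This gives the first estimate if $\lambda$ is large.

The second estimate holds because $G(0,r',\sigma)$ and $(G(r,r',\sigma)-G(0,r',\sigma))/r$ are bounded in $C^3_\sigma$, uniformly in $r,r'\in[0,\rho]$.
\end{proof}

\subsection{Removing the Boundary Value}

\begin{lemma}\label{control}
Let $\iota>0$. If $\nu$ is large and then $T$ is large, there is a real-linear map $\cC$, defined on all $b\in H_{13}$ with spectrum in $[-\Sigma,\Sigma]$, such that $\cC b|_{r=0}=b$, $\cP\cC b\in Y$ and
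\[
 \|\cP\cC b\|_Y\leq\iota\|b\|_{13},\qquad \sup_{r\leq\rho}\|(\cC b-b)/r\|_7\leq C_\nu\|b\|_{13}.
\]
The constant $C_\nu$ does not depend on $T$.
\end{lemma}
\begin{proof}
Assume $\|b\|_{13}=1$. In this proof all estimates are for $r\leq\rho$, and implicit constants are independent of $\nu$ unless $\nu$ is shown as a subscript. Put $\omega(r)=\min\{\kappa,1/r\}$.

For a source $S$ supported in $r\leq\rho$ with spectrum in $\nu/2\leq|\sigma|\leq5\nu$, we apply $\cR_\sigma$ to the pairs $(\hat S(\sigma),\overline{\hat S(-\sigma)})$, $\sigma>0$. This gives a solution $\cR S$ of $(i\partial_t+\Delta-1+F'(Q))\cR S=S$, and by Lemma \ref{high}
\begin{equation}\label{Rbound}
 \|\cR S(r)\|_n\lesssim\frac{\omega(r)}\kappa\int_0^\rho\|S(r')\|_n\,r'dr' .
\end{equation}
We also apply Lemma \ref{high} to $e_\sigma-(\sin(kr)/(kr),0)$, where $k=\sqrt{\sigma-1}$. For $|\sigma-2\nu|\leq\Sigma+2$ this gives
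\begin{equation}\label{profiles}
 \kappa e_\nu=\Big(\frac{\sin\kappa r}r,0\Big)+O\Big(\frac\omega\kappa\Big),\qquad \sqrt2\kappa\, e_\sigma=\Big(\frac{\sin\sqrt2\kappa r}r,0\Big)+O\Big(\frac\omega\kappa\Big).
\end{equation}

\emph{Step 1. A wave at frequency $2\nu$.} For a function $d(t)$ put
\[
 \Lambda(r,t)=F_{uu\bar u}(Q(r))\,\bar d(t)+F_{u\bar u\bar u}(Q(r))\,d(t).
\]
By Proposition \ref{design}(d) we can choose $d$, a linear combination of $b$ and $\bar b$, such that $-\frac\pi8\Lambda(0,t)=b(t)$. Define
\[
 c=\sqrt2\kappa\,(\e^{-6})^\flat d\,e^{-2i\nu t},\qquad Z_0=\int\left(\hat c(\sigma)f_\sigma e^{-i\sigma t}+\overline{\hat c(\sigma)}\,h_\sigma e^{i\sigma t}\right)d\sigma .
\]
Then $Z_0$ solves the equation linearized at $Q$. By \eqref{profiles},
\[
 Z_0=(\e^{-6})^\flat d\,e^{-2i\nu t}\,\frac{\sin\sqrt2\kappa r}{r}+O\Big(\frac\omega\kappa\Big)\qquad\hbox{in }H_7 .
\]

\emph{Step 2. High-frequency corrections.} By Taylor's formula, \eqref{orders} and Lemma \ref{weights}(c),
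\[
 F'(U)=F'(Q)+\cV_1+\dots+\cV_6+O_\nu(\e^7),
\]
and the time derivative of the remainder obeys the same bound. Here $\cV_n$ is a finite sum of terms $(\e^ne^{ij\gamma})^\flat e^{-i(j+l\nu)t}\phi(r)$ with $|j|+3|l|\leq n$, each acting on $z$ or on $\bar z$. For $n=1,\dots,6$ define
\[
 Z_n=-\cR\Big(\sum_{n'=1}^n\cV_{n'}Z_{n-n'}-\mathbf 1_{n=6}\,P\Big),
\]
where $P$ is as follows. By induction, the sum consists of terms with spectrum within distance $\Sigma+13$ of a point $l\nu$, where $2-n/3\leq|l|\leq2+n/3$. The value $l=0$ occurs only for $n=6$, and $P$ is the sum of the terms with $l=0$. Thus $Z_n$ is well defined for large $\nu$, and $\|Z_n(r)\|_{7+n}\lesssim_\nu1$. With $Z=Z_0+\dots+Z_6$, the terms that we have not cancelled are $O_\nu(1)$ in $H_{14}$. Therefore
\begin{equation}\label{PZ}
 \|\cP(rZ)-rP\|_Y\lesssim_\nu T^{-1/5}.
\end{equation}

\emph{Step 3. The low-frequency source.} Let $y^{(1)}$ be the part of $y$ of order $\e^3$ with $|l|=1$, and let $y^{(2)}$ be the part of order $\e^6$ with $|l|=2$. Let $Z^{(1)}$ be the part of $Z_3$ with $|l|=1$. Up to the replacement of slow coefficients by their $\flat$ versions, $P$ is the part with $l=0$ of
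\[
 \tfrac12F'''(Q)(y^{(1)},y^{(1)},Z_0)+F''(Q)(y^{(2)},Z_0)+F''(Q)(y^{(1)},Z^{(1)}).
\]
We have $y^{(1)}=\kappa\e^3(f_\nu e^{-i\nu t}+h_\nu e^{i\nu t})$. Both $y^{(2)}$ and $Z^{(1)}$ are responses to quadratic sources of size $O(\omega^2)$, and $\int_0^\rho\omega^2r\,dr\lesssim\log\kappa$. So Lemma \ref{high} and \eqref{Rbound} give
\[
 \e^{-6}|y^{(2)}|+\|Z^{(1)}\|_{10}\lesssim\frac{\omega\log\kappa}\kappa .
\]
In the cubic term we insert \eqref{profiles}. We obtain, in $H_{13}$,
\begin{equation}\label{P}
 P=\frac{\Lambda(r,t)}2\,\frac{\Xi(\kappa r)}{r^3}+O\Big(\frac{\omega^3\log\kappa}\kappa\Big),\qquad \Xi(s)=\sin^2s\,\sin\sqrt2s .
\end{equation}
In these products the factors $e^{\pm i\nu t}$ only shift frequencies. We measure each term with index $l$, including those of $Z_0$ and $Z^{(1)}$, after removing its factor $e^{-il\nu t}$. This does not affect \eqref{Rbound}, and it makes the constants in the $H_n$ bounds independent of $\nu$.

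\emph{Step 4. The source acts as a point source.} Define $w_0$ by
\[
 \hat w_0(r,\sigma)=-\int_r^\rho\frac{\sin k(r'-r)}k\,r'\hat P(r',\sigma)\,dr',\qquad k=\sqrt{\sigma-1},
\]
and $w_0=0$ for $r\geq\rho$. Then $\cP_0w_0=-rP$, and the spectrum of $w_0$ lies in $|\sigma|\leq\Sigma+13$. The error term in \eqref{P} contributes $O(\kappa^{-1}\log^2\kappa)$ to $\|w_0(r)\|_{13}$. For the main term we use
\[
 \Xi(s)=\tfrac12\sin\sqrt2s-\tfrac14\sin(2+\sqrt2)s+\tfrac14\sin(2-\sqrt2)s,
\]
which gives
\[
 \int_0^\infty\frac{\Xi(s)}s\,ds=\frac\pi4,\qquad \Big|\int_{\kappa r}^\infty\frac{\Xi(s)}s\,ds\Big|\lesssim\frac{\omega(r)}\kappa .
\]
The factor $\sin k(r'-r)/(kr')$ is bounded and has uniformly bounded variation on $[r,\rho]$. For $r=0$ it is smooth, with value $1$ at $r'=0$. An integration by parts therefore yields
\begin{equation}\label{w0}
 \|w_0(r)\|_{13}\lesssim\frac{\omega(r)+\log^2\kappa}\kappa,\qquad \|w_0(0)-b\|_{13}\lesssim\frac{\log^2\kappa}\kappa .
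\end{equation}

Finally fix a smooth $\chi_1$ supported in $[0,\rho)$ with $\chi_1(0)=1$, and put
\[
 \cC b=rZ+w_0+(b-w_0(0))\chi_1 .
\]
Its boundary value is $b$. Since $b-w_0(0)$ has spectrum in a fixed interval, \eqref{PZ} and \eqref{w0} give
\[
 \|\cP\cC b\|_Y\leq C\kappa^{-1}\log^2\kappa+C_\nu T^{-1/5},
\]
which is at most $\iota$ for large $\nu$ and $T$. The bound on $(\cC b-b)/r$ follows from the bounds on $Z_n$ and the formula for $w_0$.
\end{proof}

\subsection{The Exact Solution}

For $S\in Y$ put $\cT S=\cG S-\cC(\cG S|_{r=0})$. By Lemmas \ref{inward} and \ref{control} we can fix $\nu$ so that, for all large $T$,
\begin{equation}\label{T}
 \cT S|_{r=0}=0,\qquad\|\cP\cT S-S\|_Y\leq\tfrac12\|S\|_Y,\qquad\sup_{r\leq\rho}\|\cT S/r\|_7\lesssim\|S\|_Y .
\end{equation}
Moreover, $\cT S$ satisfies the hypotheses of Lemma \ref{rad}, so it is radiative. Indeed, only $rZ$ and the part with kernel $(1-\phi)G_2$ extend beyond $r=\rho$. Their spectra avoid $|\sigma-1|<\frac12$, and at each frequency they are bounded in $r$. All parts have compact spectrum except the one with $G_2$, and for that one we use $|kG_2|+|\partial_rG_2|\leq2$.

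\paragraph{Proof of Theorem \ref{main}} Let $z$ be $z_0$ multiplied by a smooth function of $t/T$ that equals $1$ for $t\geq T$ and $0$ for $t\leq T/2$. By Proposition \ref{approx}(b), $\sup_r\|z\|_{13}\lesssim T^{-1/10}$. We look for $w=\cT S$ such that
\begin{equation}\label{weq}
 \cP_0w+\mathbf 1_{r\leq\rho}\,r\left[F(U+z+w/r)-F(U)\right]=0 .
\end{equation}
With $\tilde v=\cT S/r$, this is the fixed point problem
\[
 S=(S-\cP\cT S)-\mathbf 1_{r\leq\rho}\,r\left[F(U+z+\tilde v)-F(U)-F'(U)\tilde v\right].
\]
The bracket equals
\[
 F(U+z)-F(U)+\big(F'(U+z)-F'(U)\big)\tilde v+\int_0^1(1-s)F''(U+z+s\tilde v)(\tilde v,\tilde v)\,ds .
\]
The functions $U$, $U_t$ and all derivatives of $F$ are bounded. By Lemma \ref{weights}(a), a product of two elements of $H_7$ lies in $H_{14}$, and so gains a factor $T^{-1/5}$ in $H_{13}$. Hence, on the unit ball of $Y$, the bracket has size and Lipschitz constant $O(T^{-1/10})$. By \eqref{T} the right side is a contraction of this ball for large $T$, and we obtain a radiative solution $w$ of \eqref{weq}.

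Put $v=U+z_0+z_1+w/r$ for $t\geq T$. Both $U-Q$ and $v-Q$ tend to zero uniformly on $r\geq\rho$. This follows from Proposition \ref{approx}, the radial Sobolev inequality and the uniform decay of one-dimensional free waves in $H^1$. So $F(U)=F(v)=0$ on $r\geq\rho$ for large $t$. Proposition \ref{approx} and \eqref{weq} then show that $v$ solves \eqref{veq} for large $t$. There is no source at the origin, because $w$ vanishes there.

Thus $u=e^{it}v$ is a solution of (NLS) for large $t$, continuous in $H^1$. It extends to a global solution that is bounded in $H^1$. Since $rz_1+w$ is radiative, the asymptotic formula follows from Proposition \ref{approx}(b) and (c). \qed

\paragraph{Proof of Corollary \ref{cor}} Let $\Pi_s$ be the projection onto spatial frequencies $|\xi|\leq s$. It commutes with translations and with $e^{it\Delta}$. As $s\to0$, it tends to zero uniformly on compact subsets of $L^2$. So a decomposition as in the corollary would give
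\[
 \lim_{s\to0}\limsup_{t\to+\infty}\|\Pi_su(t)\|_{L^2}^2=0 .
\]
By Theorem \ref{main} this limit equals $2\pi a_1^2$, because $\|\nabla u_{\rm halo}(t)\|_{L^2}\to0$. \qed

\section{Appendix}

Here we prove Proposition \ref{design}. Let $Q>0$ be a smooth function of $r^2$ with negative derivative, equal to a multiple of $e^{-r}/r$ for large $r$. Then
\[
 g(Q^2)=W:=1-\Delta Q/Q
\]
defines a smooth function $g$ on $(0,Q(0)^2]$ that vanishes near $0$. We extend it to an element of $C_c^\infty((0,\infty))$. Then $Q$ is a stationary solution of \eqref{veq}, and $V=QW'/(2Q')$. So it is enough to choose $Q$.

For $\sigma=1,2,3$ put $s_\sigma=1+h_\sigma(0)$. We will keep track of property (a) and of the following open condition:
\begin{equation}\label{open}
 s_\sigma>\tfrac12\quad\hbox{and}\quad f_\sigma\not\equiv0\hbox{ on }\{r\geq\rho\},\qquad\sigma=1,2,3 .
\end{equation}
Given \eqref{open}, property (b) says that $\mathcal D:=\partial_r(rf_1)(\rho)$ vanishes. Property (c) follows from the vanishing of
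\[
 \Gamma:=\int(S_+f_2+S_-h_2)\,r^2dr .
\]
Indeed, take a real solution of $\cL_2(f,h)=-(S_+,S_-)$ with $f(0)=0$ and $h$ decaying. By Green's formula, the Wronskian of $rf$ and $rf_2$ on $r\geq\rho$ is $\pm\Gamma$. If it vanishes, subtracting a multiple of $e_2$ makes $f$ vanish there.

\paragraph{A square well} For small $q>0$ let $R=(\pi-\arctan q)/q$, so that $q\cot qR=-1$. Let $Q_{\rm in}=\sin(qr)/(qr)$, and let $Q_{\rm out}$ be the multiple of $e^{-r}/r$ that agrees with $Q_{\rm in}$ to first order at $R$. For the profile obtained by joining them, the coefficients are
\[
 W=(1+q^2)\mathbf 1_{r<R},\qquad V=\beta\cdot(\hbox{Dirac mass at }R),\qquad\beta=\frac{1+q^2}{2(1+1/R)}<\frac35 .
\]
This means that $(rf)'$ and $(rh)'$ both jump by $-\beta r(f+h)$ at $R$. Put $k=\sqrt{\sigma+q^2}$ and $k'=\sqrt{\sigma-q^2}>\frac9{10}$.

If $(f,h)(0)=(0,1)$, then $f=0$ and $rh=\sinh(k'r)/k'$ for $r<R$. Just after the jump, $(rh)'/(rh)=k'\coth k'R-\beta>0$, so $h$ is unbounded. The solution of $L_+f=0$ with $f(0)=1$ equals $Q$ for $r<R$, and its derivative has a nonzero jump at $R$, so it is unbounded too. Thus (a) holds.

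For $e_\sigma$ we have $rf_\sigma=\sin(kr)/k$ for $r<R$. The values $X=Rf_\sigma(R)$ and $X'=Rh_\sigma(R)$ satisfy
\[
 \left(\sqrt{\sigma+1}+k'\coth k'R-\beta\right)X'=\beta X .
\]
Hence $|X'|\leq|X|\leq1$, and $|h_\sigma(0)|\leq k'/\sinh k'R\leq1/R$. The Cauchy data of $rf_\sigma$ just after the jump are $(X,\cos kR-\beta(X+X'))$. If $X=0$ they equal $(0,\pm1)$, so they never vanish. This proves \eqref{open}. It also shows that $\mathcal D=(-1)^n$ when $\sqrt{1+q^2}\,R=n\pi$.

Since $R\to\infty$ as $q\to0$, we can fix a compact interval $I$ of small values of $q$ such that $\mathcal D$ has opposite signs at its two ends. Put $\rho=\max_IR+1$.

\paragraph{Smoothing the edge} Let $\chi_2$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put
\[
 Q_0=Q_{\rm in}+\chi_2\Big(\frac{r-R}{\delta_0}\Big)(Q_{\rm out}-Q_{\rm in}).
\]
Since $Q_{\rm out}-Q_{\rm in}=O(|r-R|^2)$, this profile converges in $C^1$ to the previous one as $\delta_0\to0$, and $W$ stays bounded. The function $V$ is $O(1/\delta_0)$, it is supported in $|r-R|\leq\delta_0$, and $\int V\,dr\to\beta$.

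By \eqref{volterra} and Gronwall's inequality, solutions with given values at the origin converge uniformly on $[0,\rho]$, and so do their derivatives at $\rho$. The convergence is uniform for $q\in I$ and for bounded $\sigma$. For large $\sigma$, property (a) follows from the uniqueness in Lemma \ref{high}. So we can fix $\delta_0$ such that (a) and \eqref{open} hold for all $q\in I$, and $\mathcal D$ still has opposite signs at the ends of $I$. Let $s_\sigma^0(q)$ and $\Gamma^0(q)$ be the values of $s_\sigma$ and $\Gamma$ for $Q_0$.

\paragraph{A perturbation at the origin} For $\theta\in C_c^\infty(\Rm)$ let $M_n(\theta)=\int_0^\infty\theta^{(n)}(-s^2)s^2ds$. On functions supported in $(-\infty,0)$, the functional $M_n$ is integration against a nonzero multiple of $|\cdot|^{1/2-n}$. Hence $M_0$, $M_2$, $M_3$, $\theta''(0)$ and $\theta'''(0)$ are linearly independent. Choose $\theta=\theta_\mu$, affine in $\mu\in\Rm$, with
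\[
 M_0=0,\qquad M_2=\mu,\qquad M_3=\theta''(0)=\theta'''(0)=1 .
\]
Because $M_0=0$, there is a radial $\Theta\in C_c^\infty(\Rm^3)$ with $-\Delta\Theta(x)=\theta(-|x|^2)$. Our profile is
\[
 Q(x)=Q_0(x)+\delta^3\Theta(x/\delta).
\]
Let $(q,\mu)$ range over a compact rectangle $I\times[-\mu_0,\mu_0]$, and let $\delta\to0$. The profile is changed only for $r\lesssim\delta$. There, with $s=r/\delta$,
\[
 Q^2=1-\delta^2\big(q^2s^2/3+O(\delta)\big),\qquad W=1+q^2+\delta\,\theta(-s^2)+O(\delta^3).
\]
The errors are bounded, with all their derivatives, as functions of $s^2$. So $Q$ is still a smooth function of $r^2$ with negative derivative, and for $n\geq1$
\begin{equation}\label{gn}
 g^{(n)}(Q^2)=\delta^{1-2n}(3/q^2)^n\big(\theta^{(n)}(-s^2)+O(\delta)\big).
\end{equation}

The change in $W$ and $V$ is $O(\delta)$ in $L^1(r\,dr)$ and $O(1)$ in $L^1(dr)$. As in the previous step, solutions converge to those for $Q_0$. Thus (a), \eqref{open} and the signs of $\mathcal D$ at the ends of $I$ persist, with bounds that are uniform in $\delta$.

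The quadratic part of $N(y)$ is $\frac12g''(Q^2)Q^3(y+\bar y)^2$ plus terms with $g'$. So \eqref{gn} gives
\[
 \Gamma=\tfrac12(3/q^2)^2(s_1^0)^2s_2^0\,\mu+\Gamma^0(q)+o(1).
\]
If $\mu_0$ is large and then $\delta$ is small, $\Gamma$ has opposite signs on the two sides $\mu=\pm\mu_0$. The Poincar\'e--Miranda theorem gives a point $(q,\mu)$ where $\mathcal D=\Gamma=0$. This proves (b) and (c).

For (d), we compute
\[
 F_{uu\bar u}=g'''Q^4+4g''Q^2+2g',\qquad F_{u\bar u\bar u}=g'''Q^4+3g''Q^2 .
\]
By \eqref{gn}, at $r=0$ their sum has size $\delta^{-5}$ and their difference has size $\delta^{-3}$, so neither vanishes.

In (e), the bounds on $c_\infty$, $e_1$, $e_3$ and the two solution operators follow from the uniform convergence above, \eqref{volterra} and Gronwall's inequality. The integral bounds on $g'$ and $g''$ follow from \eqref{gn}. Together with the uniform form of \eqref{open} they give $|f_*|+|h_*|\lesssim\delta^{-1}$. Finally, \eqref{gn} and $M_3=1$ give
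\[
 K_j=\delta^{-2}\big((3/q^2)^3(s_1^0)^3s_j^0+o(1)\big),\qquad j=1,3 .
\]
This completes the proof of Proposition \ref{design}. \qed

\end{document}
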